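# Hermitian K-theory of reductive $p$-adic groups and Bernstein blocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $L$-theoretic Farrell–Jones conjecture for the Hecke algebras of reductive $p$-adic groups of arbitrary rank and of all their closed subgroups. The coefficients may be any $\mathbb Q$-algebra with involution. For uniformly regular coefficients we obtain the same colimit formula for Grothendieck–Witt spectra. In the complex case we deduce that, after inverting $2$, the Witt groups of every Bernstein block are the topological $K$-groups of its reduced $C^*$-completion.

## 1 Introduction

### 1.1 Forms on smooth representations

Let $F$ be a non-archimedean local field and $G$ a closed subgroup of $\mathrm{GL}_n(F)$, for instance the group of $F$-points of a reductive group. Let $R$ be a $\mathbb Q$-algebra with involution. Smooth representations of $G$ over $R$ are the non-degenerate modules over the Hecke algebra $\mathcal H(G;R)$ of locally constant, compactly supported measures.

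Inversion in $G$ and the involution of $R$ define an involution on $\mathcal H(G;R)$. This gives a duality $P\mapsto P^\vee=\mathrm{Hom}_G(P,\mathcal H(G;R))$ on finitely generated projective representations. A *form* on $P$ is a self-adjoint isomorphism $P\to P^\vee$. The Witt group $W(G;R)$ is the Grothendieck group of forms modulo the hyperbolic ones.

Two spectra are attached to this duality. One is the $L$-theory spectrum $L(G;R)$, always with decoration $\langle-\infty\rangle$. The other is the non-connective Grothendieck–Witt spectrum $GW(G;R)$, also called Hermitian $K$-theory. If the negative $K$-groups of $\mathcal H(G;R)$ vanish, then $\pi_0L(G;R)=W(G;R)$.

Compact induction from open subgroups respects the duality. Let $\mathrm{Orb}_{\mathcal Cop}(G)$ be the category of transitive $G$-sets with compact open isotropy. We obtain an assembly map
$$
\operatorname*{colim}_{G/U\in \mathrm{Orb}_{\mathcal Cop}(G)}L(U;R)\longrightarrow L(G;R), \tag{1}
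$$
and likewise for $GW$ and $K$. The Farrell–Jones conjecture for discrete groups has a $K$-theoretic and an $L$-theoretic half. For Hecke algebras, the second half asserts that (1) is an equivalence. This is our main result.

**Theorem 1.1** (see Theorem 4.3). *Let $G$ be a closed subgroup of $\mathrm{GL}_n(F)$ and $R$ any $\mathbb Q$-algebra with involution. Then (1) is an equivalence. If $R$ is uniformly regular, that is, Noetherian of finite global dimension, then the assembly map for $GW$ is an equivalence as well.*

The $L$-theoretic statement also holds for twisted coefficients, finite covers and adelic groups.

**Remark 1.2.** The $K$-theoretic half was proved for uniformly regular rings by Bartels and Lück [BL23], using controlled algebra and the geodesic flow. Tönies [Tön24] gave a proof in rank one, based on Waldhausen's methods [Wal78]. For discrete cocompact subgroups of reductive groups, the $L$-theoretic conjecture is contained in [BL12]. We know of no earlier $L$-theoretic result for a non-compact semisimple $p$-adic group. We use [BL23] only to pass from $L$ to $GW$ and to $W$.

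Our proof needs no controlled algebra. We first establish a statement about general invariants of categories with $G$-action.

**Theorem 1.3** (see Definition 2.6 and Theorem 3.6). *Let $G$ be a closed subgroup of $\mathrm{GL}_n(F)$. Consider a localizing, finitary, homotopy invariant functor on smooth $G$-categories. If it vanishes on the linear categories induced from compact open subgroups, then it vanishes on all linear smooth $G$-categories.*

The $L$-theory of $\mathcal D\otimes\mathcal D^{op}$ is such a functor of $\mathcal D$, although $\mathcal D$ itself carries no duality. This leads to Theorem 1.1.

Several of the ideas have precedents.

- The formulation of Theorem 1.3 is an algebraic analogue of the approach of Meyer and Nest to the Baum–Connes conjecture [MN06].
- Transfer along a compact contractible space is the basic tool of [BLR08].
- Our compactification of the building is a combinatorial version of Werner's [Wer01]. Localizing invariants of sheaves on spaces of this kind are studied in [Leh26].
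- The passage to $\mathcal D\otimes\mathcal D^{op}$ is a categorical version of the symmetric square construction in [BL12], which goes back to Farrell and Jones.

### 1.2 Bernstein blocks and their completions

Now let $R=\mathbb C$ with complex conjugation, and omit it from the notation. For connected reductive $G$, Bernstein's decomposition splits $\mathcal H(G)$ into ideals $\mathcal H(G)_{\mathfrak s}$ that are stable under the involution. Their closures $C_r^*(G)_{\mathfrak s}$ decompose the reduced $C^*$-algebra.

Algebraic $K_0$ sees only part of the $K$-theory of this completion. For $G=F^\times\times F^\times$ the unramified block is $\mathbb C[\mathbb Z^2]$, and the Bott class of the torus does not come from a projective module. Forms recover what is missing.

**Theorem 1.4** (see Theorem 5.2 and Corollary 5.3). *Let $G$ be a connected reductive $p$-adic group. For every Bernstein block $\mathfrak s$, completion induces an equivalence*
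$$
L(\mathcal H(G)_{\mathfrak s})[\tfrac12]\ \simeq\ K^{\mathrm{top}}(C^*_r(G)_{\mathfrak s})[\tfrac12].
$$

For discrete groups, the corresponding assertion is the completion conjecture discussed by Land and Nikolaus [LN18]. Inverting $2$ is necessary, see Remark 5.4.

After completion, a form on $P$ splits into a positive and a negative definite part. Their difference is its *signature* in $K_0(C_r^*G)$.

**Corollary 1.5.** *Let $G$ be a connected reductive $p$-adic group.*

1. *For every $x\in K_0(C^*_rG)$, some multiple $2^kx$ is the signature of a form on a finitely generated projective smooth representation.*
2. *If a form has signature zero, then for some $k$ the orthogonal sum of $2^k$ copies of it is stably hyperbolic.*

*Proof.* The negative $K$-groups of $\mathcal H(G)$ vanish by [BL23], so $W(G)=\pi_0L(G)$. For a $C^*$-algebra, the signature identifies $L_0$ with $K_0$ [LN18, §2.3]. By Theorem 1.4 the signature $W(G)\to K_0(C^*_rG)$ is therefore bijective after inverting $2$. ∎

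### 1.3 Structure of the paper

Section 2 introduces smooth $G$-categories and the *assembly property* of a group, and shows how this property is inherited. Section 3 proves it for $\mathrm{GL}_n(F)$, by exhibiting the trivial $G$-category as a retract of a category of sheaves on the compactified building. Section 4 applies the result to $L$-theory. Section 5 contains the comparison with $C^*$-algebras.

## 2 Smooth categories

A *td group* is a second countable, totally disconnected, locally compact group. A *category* is a small dg category over $\mathbb Q$. It is *linear* if its morphism complexes are concentrated in degree $0$. We write $D(\mathcal A)$ for the derived $\infty$-category of right modules and $\mathcal A^{\mathrm{ptr}}$ for the category of finite twisted complexes.

A *pair* $(\mathcal B,\mathcal A)$ consists of a category and a full subcategory. Let $\langle\mathcal A\rangle\subseteq D(\mathcal B)$ be the localizing subcategory generated by $\mathcal A$, and put $D(\mathcal B,\mathcal A)=D(\mathcal B)/\langle\mathcal A\rangle$.

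An *excision* is a functor of pairs that induces an equivalence on these quotients. Morita equivalences are the special case of empty subcategories. Excisions are preserved by passage to opposites and by tensoring with any category.

A sequence $\mathcal A\subseteq\mathcal B\to\mathcal B'$ is *exact* if it induces $D(\mathcal B,\mathcal A)\simeq D(\mathcal B')$. Filtered colimits of exact sequences are exact.

### 2.1 Crossed products and induction

**Definition 2.1.** A *smooth $G$-category* is a category with a strict action of the td group $G$ in which every object and every morphism has open stabilizer.

It is *proper* if there is a $G$-map $\tau$ from its objects to a $G$-set with compact open stabilizers, such that $\mathcal A(a,b)=0$ whenever $\tau(a)\ne\tau(b)$.

Functors and subcategories of smooth $G$-categories are understood to be equivariant. An equivariant functor is an excision if it is one after forgetting the action.

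For a smooth $G$-set $S$, let $\mathbb Q[S]$ have object set $S$, endomorphism rings $\mathbb Q$ and no other non-zero morphisms. We write $\mathbb Q$ for the one-object category with trivial action.

**Construction 2.2.** The objects of $\mathcal A\rtimes G$ are the pairs $(a,U)$, where $U$ is a compact open subgroup fixing $a$. The complex of morphisms $(a,U)\to(b,V)$ is the quotient of $\bigoplus_{g\in G}\mathcal A(ga,b)$ by the relations
$$[g,\varphi]=[vgu,v\varphi]\qquad(u\in U,\ v\in V).$$
Composition through $(b,V)$ is given by
$$
[h,\psi]\circ[g,\varphi]=\int_V[hvg,\ \psi\circ hv\varphi]\,dv .
$$
Here $V$ has volume one, and the integrand is locally constant. The construction commutes with filtered colimits.

For a ring $R$ with trivial action, the morphisms from $U$ to $V$ form $p_V\mathcal H(G;R)p_U$, where $p_U$ is the normalized Haar measure of $U$.

**Lemma 2.3.** *There is a conservative, colimit preserving functor $u\colon D(\mathcal A\rtimes G)\to D(\mathcal A)$ that commutes with restriction $f^*$ and extension $f_!$ along equivariant functors $f$. The functor $-\rtimes G$ preserves excisions.*

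*Proof.* As for Hecke algebras, modules over $\mathcal A\rtimes G$ are the same as $\mathcal A$-modules $M$ with a compatible smooth $G$-action. The correspondence sends $M$ to $(a,U)\mapsto M(a)^U$, and its inverse takes the colimit over $U$. Both functors are exact because we work over $\mathbb Q$. Let $u$ forget the action.

Clearly $u$ commutes with $f^*$. It sends the module represented by $(a,U)$ to the sum of the modules represented by the $ga$, for $g\in G/U$. So $f_!u\to uf_!$ is an equivalence on generators, and hence everywhere.

For a pair $i\colon\mathcal A\subseteq\mathcal B$, the quotient $D(\mathcal B,\mathcal A)$ is the kernel of $i^*$. The projection onto it is the cofibre of $i_!i^*\to\mathrm{id}$. A functor of pairs $f$ induces an adjunction between these kernels. Its unit and counit are built from $f^*$, $f_!$ and the projections, so their invertibility can be tested after applying $u$. ∎

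We also need induction from subgroups that are not open. For a totally disconnected locally compact space $Y$, let $C(Y)$ be the following linear category. Its objects are the compact open subsets of $Y$, and its morphisms $W\to W'$ are the locally constant functions $W\cap W'\to\mathbb Q$.

**Construction 2.4.** Let $H\subseteq G$ be closed and $\mathcal D$ a smooth $H$-category. An object of $\mathrm{Ind}_H^G\mathcal D$ is a locally constant map $a\colon\Omega\to\mathrm{Ob}\,\mathcal D$ with $a(gh)=h^{-1}a(g)$. Here $\Omega$ is the preimage in $G$ of a compact open subset of $G/H$.

A morphism $a\to a'$ is a locally constant family $\varphi(g)\in\mathcal D(a(g),a'(g))$ on $\Omega\cap\Omega'$ with $\varphi(gh)=h^{-1}\varphi(g)$. Composition is pointwise, extended by zero. Left translation makes this a smooth $G$-category, and $\mathrm{Ind}_H^G\mathbb Q=C(G/H)$.

**Lemma 2.5.** *The functor $\mathrm{Ind}_H^G$ preserves excisions and filtered colimits. If $\mathcal D$ is proper, then $\mathrm{Ind}_H^G\mathcal D$ has a proper full subcategory whose inclusion is a Morita equivalence.*

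*Proof.* Choose a continuous section of $G\to G/H$. Since $\mathcal D$ is smooth, restriction to the section identifies $\mathrm{Ind}_H^G\mathcal D$ with the category of locally constant families in $\mathcal D$ over compact open subsets of $G/H$. This description commutes with filtered colimits.

The constant families form a copy of $C(G/H)\otimes\mathcal D$, and every object is a finite direct sum of them. So, after forgetting the action, induction is naturally Morita equivalent to tensoring with $C(G/H)$. Hence it preserves excisions.

Let $\mathcal D$ be proper. Every compact subgroup of $G$ lies in a compact open one. We may therefore assume that the $H$-map $\tau$ takes values in a $G$-set with compact open stabilizers. For an object $a$, the function $g\mapsto g\,\tau(a(g))$ is locally constant on $\Omega/H$. The objects with $\Omega\ne\emptyset$ for which it is constant span a proper subcategory. Every object is a finite direct sum of such objects. ∎

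### 2.2 The assembly property

For a functor $E$ to spectra, write $E(\mathcal B,\mathcal A)$ for the cofibre of $E(\mathcal A)\to E(\mathcal B)$.

**Definition 2.6.** An *obstruction* for $G$ is a functor $E$ from smooth $G$-categories to spectra with the following properties.

- **(E1)** $E(\emptyset)=0$, and every excision induces an equivalence on $E(-,-)$.
- **(E2)** $E$ preserves filtered colimits.
- **(E3)** If $\mathcal A$ is linear and its morphisms carry a $G$-invariant grading by $\mathbb N$, then $E(\mathcal A_0)\simeq E(\mathcal A)$ via the inclusion of the degree zero part.
- **(E4)** $E$ vanishes on proper linear categories.

The group $G$ has the *assembly property* if $E(\mathbb Q)=0$ for every obstruction $E$.

Axiom (E3) is the form of homotopy invariance that we need. By (E1) and (E2), an obstruction is Morita invariant, sends exact sequences to cofibre sequences and sends disjoint unions to sums.

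If $\mathcal D$ is linear, then $E(\mathcal D\otimes-)$ is again an obstruction. So the assembly property implies that obstructions vanish on all linear smooth $G$-categories.

**Lemma 2.7.** *Let $E$ be an obstruction for $G$, and let $H\subseteq G$ be a closed subgroup with the assembly property. Then $E(\mathrm{Ind}_H^G\mathcal D)=0$ for every linear smooth $H$-category $\mathcal D$.*

*Proof.* Induction preserves linear categories and gradings. By Lemma 2.5, $E\circ\mathrm{Ind}_H^G$ is therefore an obstruction for $H$. ∎

**Proposition 2.8.**

1. *Compact td groups have the assembly property.*
2. *The assembly property passes to closed subgroups.*
3. *Let $q\colon G\to\bar G$ be a quotient map of td groups. If $\bar G$ has the assembly property, and so does $q^{-1}(V)$ for every compact open subgroup $V\subseteq\bar G$, then so does $G$.*
4. *The assembly property passes to finite products.*
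5. *The assembly property passes to unions of increasing sequences of open subgroups.*

*Proof.* (1) The category $\mathbb Q$ is proper.

(2) Restriction to a closed subgroup $H$ preserves proper categories. So an obstruction for $H$, composed with restriction, is an obstruction for $G$.

(3) Let $E$ be an obstruction for $G$. A proper linear $\bar G$-category is a disjoint union of categories that are Morita equivalent to categories induced from subgroups $q^{-1}(V)$. By Lemma 2.7, $E$ vanishes on it. Thus $E$ restricts to an obstruction for $\bar G$.

(4) Apply (3) to $V\times G_2\to G_2$ for compact open $V\subseteq G_1$, and then to $G_1\times G_2\to G_1$.

(5) Let $G=\bigcup_{i\geq1} G_i$. Let $\mathcal G_i$ have object set $G/G_1$, with $\mathcal G_i(x,y)=\mathbb Q$ if $x$ and $y$ agree in $G/G_i$, and zero otherwise. It is equivalent to $\mathbb Q[G/G_i]$, so $E(\mathcal G_i)=0$ by Lemma 2.7. The colimit of the $\mathcal G_i$ is equivalent to $\mathbb Q$. ∎

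The next proposition is the only place where (E3) is used. Its proof is the projective line argument of Bass, Heller and Swan.

**Proposition 2.9.** *The group $\mathbb Z$ has the assembly property.*

*Proof.* Let $\mathcal K$ be the linear path category of the quiver
$$v_i\xleftarrow{\ x_i\ }e_i\xrightarrow{\ y_i\ }v_{i+1}\qquad(i\in\mathbb Z).$$
Let $\mathcal K_+$ and $\mathcal K_-$ be the linearizations of the posets $(\mathbb Z,\le)$ and $(\mathbb Z,\ge)$. The group $\mathbb Z$ acts on all three by translation. Each is graded by path length with proper degree zero part, so an obstruction $E$ vanishes on each.

Let $\mathcal X$ and $\mathcal Y$ be the full subcategories of $\mathcal K^{\mathrm{ptr}}$ on the cones of the $x_i$ and of the $y_i$, respectively. Modules over $\mathcal K$ are diagrams on the quiver. The kernels of the restrictions to $\mathcal X$, $\mathcal Y$ and $\mathcal X\cup\mathcal Y$ consist of the diagrams that invert the corresponding arrows. Contracting these arrows therefore gives exact sequences
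$$
\mathcal X\to\mathcal K^{\mathrm{ptr}}\to\mathcal K_+^{\mathrm{ptr}},\qquad
\mathcal Y\to\mathcal K^{\mathrm{ptr}}\to\mathcal K_-^{\mathrm{ptr}},\qquad
\mathcal X\cup\mathcal Y\to\mathcal K^{\mathrm{ptr}}\to\mathbb Q^{\mathrm{ptr}}.
$$
The first two show that $E(\mathcal X)=E(\mathcal Y)=0$.

The cone of $y_j$ is the module with value $\mathbb Q$ at $v_{j+1}$ and $e_{j+1}$, and zero elsewhere. It inverts every $x_i$. Symmetrically, the cone of $x_j$ inverts every $y_i$. Hence $\mathcal X$ and $\mathcal Y$ are mutually orthogonal, and $E(\mathcal X\cup\mathcal Y)=0$. The third sequence gives $E(\mathbb Q)=0$. ∎

## 3 The compactified building

We first give a criterion for the assembly property in terms of an action on a profinite poset. We then verify it for $\mathrm{GL}_n(F)$.

### 3.1 Sheaves on profinite posets

A *profinite poset* is a cofiltered limit of finite posets, with the limit topology. A subset $S$ is *convex* if $z\le z'\le z''$ and $z,z''\in S$ imply $z'\in S$.

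For a convex subset $S$ of a finite poset $P$, let $\mathbb Q_S$ be the covariant diagram that is constant with value $\mathbb Q$ on $S$ and zero elsewhere. The bar resolution computes the derived morphisms between these diagrams. We use it to define a dg model.

**Construction 3.1.** The objects of $\mathcal S(Z)$ are the clopen convex subsets of the profinite poset $Z$. A morphism $S\to S'$ of degree $k$ is a locally constant $\mathbb Q$-valued function on the space
$$
\{z_0\le\dots\le z_k : z_0\in S,\ z_k\in S'\}.
$$
The differential is the alternating sum over the faces, where functions are extended by zero. Composition is the cup product.

For finite $P$, we have $D(\mathcal S(P))\simeq\mathrm{Fun}(P,D(\mathbb Q))$. Indeed, the singletons give the simple diagrams, and these generate.

The construction is contravariant in $Z$ and takes cofiltered limits to filtered colimits. To see this, note that clopen subsets and locally constant functions descend to some stage. By compactness, a convex subset descends to a convex subset at a later stage.

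If $G$ acts continuously on $Z$ by order automorphisms, then $\mathcal S(Z)$ is a smooth $G$-category. For a clopen down-set $S$, the complex $\mathcal S(Z)(Z,S)$ consists of the locally constant cochains on the nerve of $S$.

**Lemma 3.2.** *Let $Z'\subseteq Z$ be a closed invariant down-set whose complement $Y$ is an antichain. For every obstruction $E$ there is a cofibre sequence*
$$E(C(Y))\to E(\mathcal S(Z))\to E(\mathcal S(Z')).$$

*Proof.* The points of $Y$ are maximal in $Z$. So every compact open $S\subseteq Y$ is a clopen up-set. Let $\mathcal T$ be the full subcategory on these sets.

A chain starting in $Y$ is constant. Hence $\mathcal T(S,S')$ is $C(Y)(S,S')$ in each degree $k\ge0$, with differentials alternately $0$ and the identity. The inclusion $C(Y)\to\mathcal T$ of the degree zero part is thus a quasi-equivalence.

It remains to show that $\mathcal T\to\mathcal S(Z)\to\mathcal S(Z')$ is exact. For an up-set $S$ in a finite poset, restriction of diagrams to the complement is a localization. Its kernel is generated by the convex subsets of $S$. Passing to the colimit over finite quotients, we find that
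$$
\{\text{clopen subsets of }S\}\to\mathcal S(Z)\to\mathcal S(Z\setminus S)
$$
is exact for every compact open $S\subseteq Y$. Now take the colimit over $S$, using $Z'=\bigcap_S(Z\setminus S)$. ∎

**Proposition 3.3.** *Let $G$ act continuously on a profinite poset $Z$ by order automorphisms. Suppose that:*

1. *$\mathcal S(Z)(Z,Z)\simeq\mathbb Q$, and $\mathcal S(Z)(Z,S)$ has finite-dimensional total cohomology for every $S$;*
2. *$Z$ has a finite filtration by closed invariant down-sets, and each successive difference is an antichain consisting of finitely many orbits;*
3. *the stabilizer of every point of $Z$ has the assembly property.*

*Then $G$ has the assembly property.*

*Proof.* Let $E$ be an obstruction. Each difference in (2) is locally compact, so by Baire's theorem one of its orbits is open. Removing this orbit leaves a closed down-set. We may therefore refine the filtration until each difference is a single orbit.

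Such an orbit is locally compact, and hence homeomorphic to $G/H$, where $H$ is a stabilizer. By (3) and Lemma 2.7, $E(C(G/H))=0$. Lemma 3.2 and induction now give $E(\mathcal S(Z))=0$.

The invariant object $Z$ defines an equivariant functor $\mathbb Q\to\mathcal S(Z)^{\mathrm{ptr}}$. Let $\mathcal B$ be the full subcategory of those $M$ for which $\mathrm{Hom}(Z,M)$ is acyclic. By (1), the evaluation map $H^*\mathrm{Hom}(Z,M)\otimes Z\to M$ can be formed in $\mathcal S(Z)^{\mathrm{ptr}}$ for every $M$, and its cone lies in $\mathcal B$.

Thus $Z$ generates the quotient by $\mathcal B$. Its endomorphisms in the quotient are still $\mathbb Q$, because it is left orthogonal to $\mathcal B$. So $(\mathbb Q,\emptyset)\to(\mathcal S(Z)^{\mathrm{ptr}},\mathcal B)$ is an excision, and the composite
$$
E(\mathbb Q)\to E(\mathcal S(Z)^{\mathrm{ptr}})\to E(\mathcal S(Z)^{\mathrm{ptr}},\mathcal B)
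$$
is an equivalence. The middle term vanishes, so $E(\mathbb Q)=0$. ∎

### 3.2 Lattice chains

Let $\mathcal O\subseteq F$ be the valuation ring, $\varpi$ a uniformizer and $V=F^n$. Let $\mathcal M$ be the set of non-zero finitely generated $\mathcal O$-submodules of $V$.

A *chain* is a non-empty subset $\sigma\subseteq\mathcal M$ that is totally ordered by inclusion and satisfies $\varpi\sigma=\sigma$. All members of a chain span the same subspace, whose dimension is the *rank* of the chain. Its *size* is the number of its homothety classes, and is at most its rank.

Let $Z$ be the set of chains, ordered by inclusion. The chains of rank $n$ are the simplices of the Bruhat–Tits building of $\mathrm{PGL}_n(F)$. Those of lower rank form the boundary.

Fix a lattice $\Lambda$. For $M\in\mathcal M$ and $r\ge1$ put
$$
k(M)=\max\{k: M\subseteq\varpi^k\Lambda\},\qquad \rho_r(M)=M+\varpi^{k(M)+r}\Lambda .
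$$
The map $\rho_r$ preserves $k$ and inclusions, commutes with $\varpi$, and satisfies $\rho_r\rho_{r'}=\rho_r$ for $r\le r'$. Its image $\mathcal M_r$ consists of finitely many homothety classes of lattices. Let $Z_r$ be the finite poset of chains in $\mathcal M_r$.

**Lemma 3.4.** *The maps $\rho_r$ identify $Z$ with $\lim_rZ_r$. The action of $\mathrm{GL}(V)$ on $Z$ is continuous. Rank and size are lower semicontinuous.*

*Proof.* Represent each homothety class by its *normalized* member, the one with $k=0$. A submodule $M\subseteq\Lambda$ is the intersection of the $M+\varpi^r\Lambda$. By compactness of $\Lambda$, every compatible system of such modules arises in this way. Therefore $\mathcal M/\varpi^{\mathbb Z}=\lim_r\mathcal M_r/\varpi^{\mathbb Z}$.

A non-empty set of classes is a chain if and only if any two of its normalized members satisfy $\varpi M\subseteq N\subseteq M$, in one of the two orders. This condition holds if and only if it holds after every $\rho_r$. This proves the first claim.

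If $\varpi^c\Lambda\subseteq g\Lambda\subseteq\varpi^{-c}\Lambda$, then $\rho_r(gM)=\rho_r(g\rho_{r+2c}M)$. Moreover $\rho_r(gM)=\rho_r(M)$ for $g\in1+\varpi^r\mathrm{End}(\Lambda)$. So the action is continuous.

The size of $\sigma$ is the maximum over $r$ of the size of $\rho_r\sigma$. The rank of a normalized $M$ is the maximum over $r$ of the minimal number of generators of $\rho_r(M)/\varpi^r\Lambda$. Both are therefore lower semicontinuous. ∎

**Lemma 3.5.** *Let $\mathcal N$ be a non-empty set of lattices that is closed under sums and under $\varpi^{\pm1}$, and that has finitely many homothety classes. Then the poset of chains in $\mathcal N$ is contractible.*

*Proof.* This is the face poset of a flag complex whose vertices are the homothety classes. Two classes are adjacent if they have representatives with $M\subsetneq N\subsetneq\varpi^{-1}M$.

For this proof, define $k$ with respect to a lattice $\Lambda_0\in\mathcal N$. Let $d(M)$ be the least $d\geq 0$ with $\varpi^{k(M)+d}\Lambda_0\subseteq M$. Only the class of $\Lambda_0$ has $d=0$. We remove the other vertices one at a time, without changing the homotopy type.

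Let $d\ge1$ be the largest value on the remaining vertices. Among the remaining normalized lattices with this value, choose $M$ maximal under inclusion. Put $M'=M+\varpi^{d-1}\Lambda_0\in\mathcal N$. It is adjacent to $M$, and it has not been removed because $d(M')<d$.

Let $N$ be a remaining neighbour of $M$, with $M\subsetneq N\subsetneq\varpi^{-1}M$. Then $k(N)$ is $-1$ or $0$. In the first case $d(N)\le d$. In the second case $d(N)\le d-1$, by maximality of $M$. In both cases $\varpi^{d-1}\Lambda_0\subseteq N$, and so
$$M'\subseteq N\subseteq\varpi^{-1}M'.$$
Hence the link of $M$ is a cone with apex $M'$, and $M$ can be removed. ∎

**Theorem 3.6.** *The group $\mathrm{GL}_n(F)$ has the assembly property. So does every td group that is, modulo a compact normal subgroup, a closed subgroup of a finite product of groups $\mathrm{GL}_{n_i}(F_i)$, or of $\mathrm{GL}_n$ over the finite adeles of a global field.*

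*Proof.* We argue by induction on $n$ and check the three conditions of Proposition 3.3 for $Z$.

(1) The set $\mathcal M_r$ is closed under sums, so $Z_r$ is contractible by Lemma 3.5. Hence $\mathcal S(Z)(Z,Z)\simeq\mathbb Q$.

The diagrams on $Z_r$ belonging to the principal down-sets $\{\tau\le\sigma\}$ generate all finite diagrams. It therefore suffices to show that the preimage of $\{\tau\le\sigma\}$ in $Z_{r'}$ is contractible for every $r'\ge r$. This preimage is the poset of chains in
$$\mathcal N=\{M\in\mathcal M_{r'}:\rho_r(M)\in\sigma\}.$$
Let $M,M'\in\mathcal N$, say with $\rho_r(M)\subseteq\rho_r(M')$. Then $k(M+M')=k(M')$ and $\rho_r(M+M')=\rho_r(M')$. So $\mathcal N$ is closed under sums, and Lemma 3.5 applies.

(2) Order the pairs (rank, size) lexicographically. The chains of type at most $(j,m)$ form the set
$$\{\text{rank}\le j-1\}\cup\big(\{\text{rank}\le j\}\cap\{\text{size}\le m\}\big).$$
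It is an invariant down-set, and it is closed by Lemma 3.4. The chains of type exactly $(j,m)$ form an antichain. They fall into finitely many orbits, since the lengths of the successive quotients determine a chain up to $\mathrm{GL}(V)$.

(3) The stabilizer of a chain of rank $n$ acts on the ordered set $\sigma\cong\mathbb Z$ by translations, with compact open kernel. It has the assembly property by Propositions 2.8 and 2.9.

The stabilizer of a chain of rank $j<n$ is a closed subgroup of the stabilizer $P$ of its span. The Levi quotient $\mathrm{GL}_j(F)\times\mathrm{GL}_{n-j}(F)$ of $P$ has the assembly property, by induction and Proposition 2.8(4). The preimage in $P$ of a compact open subgroup $U$ is $F^{j(n-j)}\rtimes U$. This is an increasing union of compact open subgroups. So $P$ and its closed subgroups have the assembly property, by Proposition 2.8.

This proves the first claim. The second follows from Proposition 2.8, because the adelic group is an increasing union of open subgroups of the form $\prod_{v\in S}\mathrm{GL}_n(F_v)\times(\text{compact})$ with $S$ finite. ∎

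## 4 The $L$-theory of $G$

### 4.1 A recollection on $L$-theory

An *involution* on a category $\mathcal C$ is a dg functor $*\colon\mathcal C^{op}\to\mathcal C$ whose square is the identity. We write $L$ for Schlichting's stabilized $L$-theory and $GW$ for his Karoubi–Grothendieck–Witt theory [Sch17, §8]. See [CDH+26] for an $\infty$-categorical treatment. On rings, $L$ is $L$-theory with decoration $\langle-\infty\rangle$.

Since $2$ is invertible, the following facts hold. All functors and subcategories in them respect the involutions.

- **(L1)** $L$ preserves filtered colimits, $L(\emptyset)=0$, and excisions induce equivalences on $L(-,-)$. More precisely, $L(\mathcal B,\mathcal A)$ is the $L$-theory of the Verdier quotient. These are the invariance and localization theorems [Sch17, Theorems 8.9 and 8.10].
- **(L2)** $L$ vanishes on hyperbolic categories. Hence $L(\mathcal B,\mathcal A)=0$ if the quotient is generated by two mutually orthogonal subcategories that are exchanged by the involution.
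- **(L3)** If $\mathcal C$ is linear, then $L(\mathcal C)\simeq L(\mathcal C[s])$, where $s^*=s$. For rings this is Karoubi's homotopy invariance [Kar06], and the general case follows by (L1).
- **(L4)** There is a natural cofibre sequence $K_{hC_2}\to GW\to L$, with non-connective $K$-theory [Sch17, Theorem 8.14].

For rings, $L$ agrees with projective $L$-theory after inverting $2$. The two agree integrally if the negative $K$-groups vanish [Ran92].

Let $\mathcal C$ be a smooth $G$-category with an equivariant involution. Then $\mathcal C\rtimes G$ has the involution
$$(a,U)^*=(a^*,U),\qquad [g,\varphi]^*=[g^{-1},g^{-1}\varphi^*].$$
For a smooth $G$-set $S$ put
$$
L^G(S;\mathcal C)=L\big((\mathbb Q[S]\otimes\mathcal C)\rtimes G\big).
$$
This functor sends disjoint unions to sums. The inclusion of the fibre over the base point gives $L^G(G/H;\mathcal C)\simeq L(\mathcal C\rtimes H)$.

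We extend $L^G(-;\mathcal C)$ by colimits to presheaves of spaces on the category of transitive smooth $G$-sets. Let $E_{\mathcal Cop}$ be the presheaf that is contractible on the orbits with compact isotropy and empty on the others. The *assembly map* is induced by $E_{\mathcal Cop}\to *$, and we denote its cofibre by $O(\mathcal C)$. For $\mathcal C=R$ this is the map (1).

**Lemma 4.1.** *If $\mathcal C$ is proper, and $\tau(a^*)=\tau(a)$ for all objects $a$, then $O(\mathcal C)=0$.*

*Proof.* By additivity we may assume that $\tau$ takes values in one orbit $G/U$. Let $\mathcal C'$ be the fibre over the base point. Its inclusion gives $L^U(S;\mathcal C')\simeq L^G(S;\mathcal C)$, naturally in the $G$-set $S$.

Restriction of presheaves from $G$ to $U$ preserves colimits, so this equivalence extends to all presheaves. The restriction of $E_{\mathcal Cop}$ to $U$ is the point. ∎

### 4.2 The norm of a category

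For any smooth $G$-category $\mathcal D$, let $N\mathcal D=\mathcal D\otimes\mathcal D^{op}$. We give it the involution that exchanges the two factors, with the Koszul sign.

**Proposition 4.2.** *Let $\mathcal C$ be a linear smooth $G$-category with involution. Then $\mathcal D\mapsto O(N\mathcal D\otimes\mathcal C)$ is an obstruction.*

*Proof.* Axioms (E1)–(E3) are stable under colimits of functors. It suffices to check them for
$$\Phi(\mathcal D)=L\big((N\mathcal D\otimes\mathcal C)\rtimes G\big),$$
since we may then replace $\mathcal C$ by $\mathbb Q[G/U]\otimes\mathcal C$. Axiom (E2) follows from (L1).

(E1) Let $(\mathcal B,\mathcal A)$ be a pair. In $N\mathcal B$ consider the full subcategories
$$\mathcal J_1=\mathcal A\otimes\mathcal B^{op},\qquad \mathcal J_2=\mathcal B\otimes\mathcal A^{op},\qquad \mathcal J=\mathcal J_1\cup\mathcal J_2 .$$
The involution exchanges $\mathcal J_1$ and $\mathcal J_2$, and both contain $N\mathcal A$. We write a tilde for the operation $(-\otimes\mathcal C)\rtimes G$.

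We claim that $\tilde{\mathcal J}_1$ and $\tilde{\mathcal J}_2$ are mutually orthogonal modulo $\widetilde{N\mathcal A}$. Let $\Gamma=i_!i^*$ be the colocalization onto $\langle\tilde{\mathcal J}_1\rangle$, and let $Y\in\langle\tilde{\mathcal J}_2\rangle$.

We first show that $\Gamma Y\in\langle\widetilde{N\mathcal A}\rangle$. By Lemma 2.3 this can be tested after forgetting the action. There $\Gamma$ is the colocalization onto $\langle\mathcal A\rangle$ in the first tensor factor, and it leaves the other factors unchanged. The assertion follows.

The cofibre of $\Gamma Y\to Y$ is right orthogonal to $\tilde{\mathcal J}_1$, and in particular to $\widetilde{N\mathcal A}$. So it is the localization of $Y$. Hence all maps from $\tilde{\mathcal J}_1$ to $Y$ vanish in the quotient. The other direction is symmetric, which proves the claim.

By (L2) we get $L(\tilde{\mathcal J},\widetilde{N\mathcal A})=0$, and therefore
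$$\Phi(\mathcal B,\mathcal A)\simeq L(\widetilde{N\mathcal B},\tilde{\mathcal J}).$$
Now $D(N\mathcal B,\mathcal J)\simeq D(\mathcal B,\mathcal A)\otimes_{D(\mathbb Q)}D(\mathcal B^{op},\mathcal A^{op})$. Thus an excision of pairs $(\mathcal B,\mathcal A)$ induces an excision of the pairs $(N\mathcal B,\mathcal J)$. We conclude by Lemma 2.3 and (L1).

(E3) Let $\mathcal A$ be linear and graded. Then $\mathcal R=\widetilde{N\mathcal A}$ is linear and graded by total degree. Its involution preserves the grading, and $\mathcal R_0=\widetilde{N\mathcal A_0}$.

Multiplication by $s^m$ in degree $m$ defines an involution preserving functor $\mathcal R\to\mathcal R[s]$. At $s=1$ it is the identity, and at $s=0$ it is the projection onto $\mathcal R_0$. By (L3), $L(\mathcal R_0)\simeq L(\mathcal R)$.

(E4) Let $\mathcal D$ be proper, with $\tau$ taking values in $T$. Send an object $(a,b,c)$ of $N\mathcal D\otimes\mathcal C$ to the unordered pair $\{\tau(a),\tau(b)\}$. This map is invariant under the involution, and unordered pairs in $T$ have compact open stabilizers. So Lemma 4.1 applies. ∎

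### 4.3 A formula for the $L$-theory spectrum

**Theorem 4.3.** *Let $G$ be one of the groups in Theorem 3.6, and let $\mathcal C$ be a linear smooth $G$-category with involution. Then*
$$
\operatorname*{colim}_{G/U\in\mathrm{Orb}_{\mathcal Cop}(G)}L(\mathcal C\rtimes U)\longrightarrow L(\mathcal C\rtimes G)
$$
*is an equivalence. If $G$ is closed in $\mathrm{GL}_n(F)$ and $\mathcal C=R$ is a uniformly regular ring with trivial action, the same holds for $GW$.*

*Proof.* By Theorem 3.6, the obstruction of Proposition 4.2 vanishes on $\mathbb Q$. Its value there is $O(\mathcal C)$.

Under the additional hypotheses, the $K$-theoretic assembly map is an equivalence by the theorem of Bartels and Lück [BL23]. It remains one after taking homotopy orbits under $C_2$. The claim for $GW$ follows from (L4). ∎

The extended Bruhat–Tits building is a model for $E_{\mathcal Cop}$. So the colimit can be computed from its cells.

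**Example 4.4.** Let $G$ be semisimple and simply connected. A chamber $\Delta$ is a strict fundamental domain for the building. Hence $L(G;R)$ is the colimit of the spectra $L(G_\sigma;R)$ of the parahoric subgroups, taken over the faces $\sigma$ of $\Delta$. For $\mathrm{SL}_2(F)$ this is the $L$-theoretic counterpart of the pushout square in [Tön24].

Take $R=\mathbb C$. For compact $U$, the group $\pi_qL(U)$ is the representation group of $U$ if $q$ is even, and zero if $q$ is odd. The skeletal filtration thus gives a spectral sequence converging to $\pi_*L(G)$, whose even rows are the chamber homology of $G$.

## 5 The $L$-theory of Bernstein blocks

In this section $G$ is a closed subgroup of $\mathrm{GL}_n(F)$, and the coefficients are $\mathbb C$ with complex conjugation. We write $K^{\mathrm{top}}$ for topological $K$-theory.

### 5.1 A recollection on $C^*$-algebras

For a separable $C^*$-algebra $B$, let $L(B)$ be the fibre of $L(B^+)\to L(\mathbb C)$. Land and Nikolaus construct an equivalence
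$$L(B)[\tfrac12]\simeq K^{\mathrm{top}}(B)[\tfrac12]$$
that is natural in $B$ [LN18, Theorem C].

Let $\mathcal P(B)$ be the category of projections in $B$, with morphisms $qBp$ from $p$ to $q$. Its inclusion into $\mathcal P(B^+)$ gives a natural map $L(\mathcal P(B))\to L(B)$, which is an equivalence for unital $B$. The functor $\mathbb C\rtimes G\to\mathcal P(C_r^*G)$, $U\mapsto p_U$, therefore induces the *completion map*
$$
L(G)[\tfrac12]\longrightarrow K^{\mathrm{top}}(C^*_rG)[\tfrac12]. \tag{2}
$$

Write $\mu_A\colon K_*^{G}(\underline EG;A)\to K_*(A\rtimes_rG)$ for the Baum–Connes assembly map. We use the following facts.

- **(B1)** The map $\mu_A$ is compatible with mapping cones and with equivariant Morita equivalences. Its source commutes with inductive limits in $A$. It is bijective for $A=C_0(S)$ if $S$ is a countable $G$-set with compact open stabilizers [CE01, MN06].
- **(B2)** If $K_*(A\rtimes H)=0$ for all compact subgroups $H$, then $K^G_*(\underline EG;A)=0$ [CEO04].
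- **(B3)** The map $\mu_{\mathbb C}$ is bijective for reductive $p$-adic groups [Laf02], and for all linear algebraic groups over $p$-adic fields of characteristic zero [CEN03].

### 5.2 The comparison of two cubes

Take the product of the building of $\mathrm{PGL}_n(F)$ with the real line, subdivided at the integers. Let $g\in\mathrm{GL}_n(F)$ act on the line by translation by the valuation of $\det g$. Let $X$ be the barycentric subdivision of this product. Its stabilizers are compact open. Every compact subgroup has a contractible fixed set, because $X$ is CAT(0).

The vertices of $X$ are coloured by $I=\{0,\dots,n\}$. For $J\subseteq I$, let $X_J$ be the set of simplices with colour set $J$, so that $X_\emptyset$ is a point. The face maps make $J\mapsto X_J$ a cube of smooth $G$-sets, and
$$\operatorname*{colim}_{J\ne\emptyset}X_J\simeq X\simeq E_{\mathcal Cop}.$$
By Theorem 4.3, the cube $J\mapsto L^H(X_J;\mathbb C)$ is therefore cocartesian for every closed subgroup $H\subseteq G$.

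Following Kasparov and Skandalis [KS91], we model the same cube by $C^*$-algebras. Let $A_J$ be the algebra of compact operators on $\ell^2(X_I)$ that are block diagonal with respect to the fibres of the surjection $X_I\to X_J$. It is equivariantly Morita equivalent to $C_0(X_J)$. For $J'\subseteq J$ we have $A_J\subseteq A_{J'}$.

**Lemma 5.1.** *For every closed subgroup $H\subseteq G$ there is a map of cubes*
$$
c_J\colon L^H(X_J;\mathbb C)[\tfrac12]\longrightarrow K^{\mathrm{top}}(A_J\rtimes_rH)[\tfrac12].
$$
*The map $c_J$ is an equivalence if $J\neq\emptyset$ or if $H$ is compact. For $H=G$, the map $c_\emptyset$ is equivalent to (2).*

*Proof.* Let $\mathcal A_J$ have object set $X_I$. Put $\mathcal A_J(x,y)=\mathbb C\,e_{yx}$ if $x$ and $y$ have the same image in $X_J$, and zero otherwise. Here the $e_{yx}$ are the matrix units. The projection $\mathcal A_J\to\mathbb Q[X_J]\otimes\mathbb C$ is an equivalence, natural in $J$.

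Put $B=A_J\rtimes_rH$, with unitary multipliers $u_h$. Define an involution preserving functor $\mathcal A_J\rtimes H\to\mathcal P(B)$ by
$$(x,U)\mapsto e_{xx}p_U,\qquad [h,\varphi]\mapsto p_V\varphi u_hp_U .$$
It is natural in $J$, and it induces $c_J$.

Suppose that $J\ne\emptyset$ or that $H$ is compact. Then $H$ acts on $X_J$ with compact stabilizers, so the morphism spaces of $\mathcal A_J\rtimes H$ are finite-dimensional. They inject with dense image into the corresponding corners of $B$. Hence the functor is fully faithful.

For a finite set $\Sigma\subseteq X_I$ and a compact open $U\subseteq H$ fixing it pointwise, put $p=\sum_{x\in\Sigma}e_{xx}p_U$. These projections form an increasing approximate unit of $B$. So the target of $c_J$ is the colimit of the spectra $K^{\mathrm{top}}(pBp)[\frac12]$.

The objects $(x,V)$ with $x\in\Sigma$ and $V\supseteq U$ span a subcategory that is Morita equivalent to $pBp$. These subcategories exhaust $\mathcal A_J\rtimes H$. Thus $c_J$ is the colimit of the equivalences $L(pBp)[\frac12]\simeq K^{\mathrm{top}}(pBp)[\frac12]$.

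Finally, let $\lambda$ be the permutation representation on $\ell^2(X_I)$. The assignment $u_g\mapsto\lambda_g\otimes u_g$ identifies $A_\emptyset\rtimes_rG$ with $A_\emptyset\otimes C_r^*G$. Fix $x\in X_I$. The objects $(x,U)$ span a subcategory that is Morita equivalent both to $\mathcal A_\emptyset\rtimes G$ and to $\mathbb C\rtimes G$. On it, our functor is the completion followed by the corner embedding $b\mapsto e_{xx}\otimes b$. This embedding is an equivalence on $K^{\mathrm{top}}$. ∎

**Theorem 5.2.** *Let $G$ be a closed subgroup of $\mathrm{GL}_n(F)$. The completion map (2) is an equivalence if and only if the Baum–Connes assembly map of $G$ is bijective after inverting $2$. In particular, (2) is an equivalence for all groups in (B3).*

*Proof.* Let $T$ be the iterated mapping cone of the cube of $G$-$C^*$-algebras $A_J$. Reduced crossed products commute with mapping cones. So for closed $H\subseteq G$, the spectrum $K^{\mathrm{top}}(T\rtimes_rH)$ is the total fibre of the cube $J\mapsto K^{\mathrm{top}}(A_J\rtimes_rH)$.

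If $H$ is compact, Lemma 5.1 identifies this cube, after inverting $2$, with a cocartesian cube. Hence $K_*(T\rtimes H)[\frac12]=0$. Apply (B2) to the tensor product of $T$ with the UHF algebra $M_{2^\infty}$. We obtain
$$K_*^G(\underline EG;T)[\tfrac12]=0 .$$

By (B1), $\mu_{A_J}$ is bijective for $J\ne\emptyset$, and $\mu_{A_\emptyset}$ is equivalent to $\mu_{\mathbb C}$. By the five lemma, $\mu_{\mathbb C}[\frac12]$ is bijective if and only if $\mu_T[\frac12]$ is. By the last display, this happens if and only if $K_*(T\rtimes_rG)[\frac12]=0$. That is the condition for the target cube in Lemma 5.1 to be cocartesian for $H=G$.

The source cube is cocartesian, and $c_J$ is an equivalence for $J\ne\emptyset$. So the target cube is cocartesian if and only if $c_\emptyset$ is an equivalence. ∎

**Corollary 5.3.** *If $G$ is connected reductive, then for every Bernstein block $\mathfrak s$ completion induces an equivalence*
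$$L(\mathcal H(G)_{\mathfrak s})[\tfrac12]\simeq K^{\mathrm{top}}(C^*_r(G)_{\mathfrak s})[\tfrac12].$$

*Proof.* Every inertial class contains a unitary cuspidal representation, and normalized parabolic induction commutes with Hermitian duals. So each block is stable under the Hermitian dual, and each ideal $\mathcal H(G)_{\mathfrak s}$ is stable under the involution.

The algebra $\mathcal H(G)$ is the direct sum of these ideals, and $C_r^*G$ is the $C^*$-direct sum of their closures. Hence (2) is the direct sum of the maps in the statement. It is an equivalence by Theorem 5.2, and so is each summand. ∎

**Remark 5.4.** Completion is not an integral equivalence in $L$-theory; compare [LNS22]. Take the unramified block $\mathbb C[\mathbb Z^2]$ of $F^\times\times F^\times$. By the Shaneson splitting, $L_2(\mathbb C[\mathbb Z^2])$ is generated by a class from $L_2(\mathbb C)$ and a product of two classes of degree one.

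There is a multiplicative map from connective topological $K$-theory to $L$-theory. It is bijective in degree one and has image $2L_2$ in degree two [LN18, Theorems A and B]. So this product becomes divisible by $2$ in $L_2(C^*_r\mathbb Z^2)\cong\mathbb Z^2$, and completion is not surjective.

**Remark 5.5.** The building entered the proof of Theorem 4.3 only through Proposition 3.3. The map (1) is defined for every td group, and it is an equivalence whenever the group has the assembly property. We do not know whether every td group has this property. The $K$-theoretic conjecture for arbitrary td groups, as stated in [Tön24], is not settled by our arguments either.
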